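# Enough projective sets without the axiom of choice

Claude

*Autonomous unpublished manuscript*

**Abstract.** The presentation axiom says that every set is a surjective image of a projective set. We prove that it does not imply the axiom of choice over ZF, nor even choice for families of size $\aleph_1$. No large cardinals are used. The model comes from a proper-class tower of atomic toposes, following the idea Roberts used to refute WISC.

## 1. Introduction

A set $P$ is *projective* if every $P$-indexed family of nonempty sets has a choice function. The *presentation axiom* PAx, also called CoSHEP, says that every set is a surjective image of a projective set [1, 2].

PAx implies dependent choice (DC): lift a total relation on $X$ to a self-map of a projective cover of $X$, and iterate. In 1979 Blass [2] proved that PAx implies the full axiom of choice (AC) in the presence of his axiom SVC, "small violations of choice". SVC holds in all ordinary permutation models and symmetric extensions, so none of these separates PAx from AC. Whether PAx implies AC in ZF has, to my knowledge, remained open since then.

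The closest results I know are these.

- Without excluded middle, presheaf and realizability toposes have enough projectives while choice can fail.
- Krivine's classical realizability models [7] satisfy a choice scheme for a non-extensional membership relation, which yields DC in the associated model of ZF.
- Karagila [5] gives symmetric extensions with choice for families indexed by ordinals and by certain non-well-orderable sets.
- Kihara [6] shows that, for atomic toposes, an atomic form of PAx is equivalent to the internal axiom of choice.

We settle the question for ZF.

**Theorem 1.** *If ZF is consistent, then so is ZF + PAx together with the following statements:*

1. *some $\omega_1$-indexed family of nonempty sets has no choice function;*
2. *the reals cannot be well-ordered.*

The free module on a projective set is a projective module. So we also obtain:

**Corollary 2.** *If ZF is consistent, the statement "over every ring, every module is a quotient of a free projective module" does not imply choice for $\omega_1$-indexed families.*

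**Method.** Roberts [11] builds a class-length tower of atomic toposes in which power sets stabilise. Every set lives at a bounded level, and a fresh higher level defeats any proposed set of covers. We use the fresh level to *supply* a cover.

Level $\gamma$ adds a set $P_\gamma$, a surjection from it onto an initial part of the universe, and generic choice functions on it. The members of $P_\gamma$ are generic subsets of the earlier levels, as in Monro [9]. Adding choice functions generically goes back to Pincus [10].

The difficulty is that later levels create new $P_\gamma$-indexed families, and we must choose from these without adding subsets to $P_\gamma$. Proposition 7 does this.

## 2. Sites and their models

We work over a countable transitive model $V$ of ZFC. As usual, passing to finite fragments gives a relative consistency proof. All categories, names and choices are in $V$. Only generics lie outside it.

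A *site* is a small category with amalgamation: any two morphisms with a common domain can be completed to a commutative square. A morphism $s\to s'$ is an *extension* of $s$, and $s/\mathcal A$ is the category of extensions of $s$.

A *generic* for a site $\mathcal A$ is a sequence $s_0\to s_1\to\cdots$ such that every morphism $s_n\to e$ can be followed by some $e\to s_m$ to give the bonding map. Generics exist starting from any object. A *realization* of $e$ is an element of $\operatorname{colim}_n\mathcal A(e,s_n)$. By amalgamation, a realization of $s$ extends to every extension of $s$.

Fix a set of functors $F:\mathcal A\to\mathrm{Set}$. The elements of $\operatorname{colim}F(s_n)$ serve as atoms. A *name over $e$* is either an element of some $F(e)$, or a set of pairs $(f,\dot y)$ with $f:e\to e'$ and $\dot y$ a name over $e'$. Its value under a realization $r$ of $e$ is the evident atom in the first case. In the second it is
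$$\dot x^r=\{\dot y^{r'}:(f,\dot y)\in\dot x,\ r'f=r\}.$$

Let $M_{\mathcal A}$ be the collection of all values. This is the usual universe of sets of the atomic topos on $\mathcal A^{\rm op}$, and it satisfies ZFA, that is, ZF with a set of atoms [3, 4]. We use the following standard facts.

**Homogeneity.** Any two generics with realizations of $e$ are isomorphic by back-and-forth [8]. So the truth of $\varphi(\dot x^r)$ depends only on $e$ and $\dot x$, and we say that $\varphi(\dot x)$ holds *over $e$*. This relation is definable in $V$ by the usual recursion. A statement holds over $e$ iff it holds over an extension of $e$. An existential statement holds iff it has a named witness over some extension.

**Definability.** Given a realization of $s$, an object is *defined over $s$* if it is the value of a name over $s$. We identify names that are equal over $s$. Every object is defined over some $s_n$. The objects defined over $s$ are closed under definable operations and under forming families indexed in $V$. An object is *global* if it has compatible names over all objects of the site. When realizations are among the atoms, each function $r\mapsto\dot x^r$ is global.

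**Orbits.** Two objects are in the same *orbit over $s$* if they are values of one name under two realizations, over $s$, of one extension of $s$. A set defined over $s$ is the union of a family of orbits indexed by a set of $V$. Conversely, every such union is defined over $s$.

**Projections.** A functor $F:\mathcal A\to\mathcal B$ is a *projection* if for every $Fs\to t$ there is $s\to s'$ such that $Fs\to Fs'$ factors through $Fs\to t$. A projection sends generics to generics. So $M_{\mathcal B}$ is a transitive submodel of $M_{\mathcal A}$, and objects defined over $Fs$ are defined over $s$.

## 3. The tower

We define sites $\mathcal C_\gamma$ with initial objects $0$ and restriction functors $s\mapsto s|\beta$. Objects of $\mathcal C_\gamma$ have *height* $\gamma$. Put $M_\gamma=M_{\mathcal C_\gamma}$.

Sections 3–5 form one simultaneous induction. We treat $\mathcal C_\gamma$ first, then the "state sites" of level $\gamma$ in order of length, then $\mathcal C_{\gamma+1}$. Each category is proved to be a site before its model is used.

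The model $M_\gamma$ will contain the following.

- A set $A$ of atoms, and further atoms $W_\beta$ for $\beta\le\gamma$, namely the realizations of objects of $\mathcal C_\beta$.
- Sets $P_\beta$ for $\beta<\gamma$, whose members are the *points of level $\beta$*. Their disjoint union is $U_\gamma$.
- The set $X_\gamma$ of all objects of $M_\gamma$ of rank at most $\gamma$ built from atoms in $A$ only.
- The set $Y_\gamma$, where $Y_0=A$ and $Y_\gamma=\mathcal P(U_\gamma)^{M_\gamma}$ for $\gamma>0$.
- For each $t\in\mathcal C_\gamma$, a set $N(t)\subseteq Y_\gamma$ defined over $t$ and increasing along extensions. We write $N(r)$ for its value under a realization $r$.

A *code* is a nonempty finite string of points and natural numbers. Its *level* is the highest level of a point in it, or $-1$ if it has none. Let $H_\gamma$ be the set of codes of level $<\gamma$.

A *coding* of a set is an injection assigning to each member an ordinal *tag* and a code. A coded family is *thin* if it has a *bound*: a function $B:\omega\to\omega$ in $V$ such that each code $z$ is carried by at most $B(|z|)$ members.

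### The base

$\mathcal C_0$ is the category of subsets of $\omega$ and injections. We identify any countable set with an object of it. Let $A$ be the colimit of the generic, and let $N(t)$ be the image of $t$ in $A$.

### Points

An object of $\mathcal D_\gamma$ is a pair $(t,\chi)$ with $t\in\mathcal C_\gamma$. Here $\chi$ is a partial function from $N(t)\setminus N(0)$ to $X_\gamma$, defined over $t$. Its domain must have a thin coding with codes in $H_\gamma$, also defined over $t$. The members of $\operatorname{dom}\chi$ are the *constants* of level $\gamma$.

A morphism $(t,\chi)\to(t',\chi')$ is a morphism $t\to t'$ such that
$$\chi'\restriction N(t)=\chi .$$
The union along a generic is a function $\chi_\gamma$. Put $P_\gamma=\operatorname{dom}\chi_\gamma\subseteq Y_\gamma$. Each individual point or code of level $\gamma$ belongs to $M_\gamma$.

### Programs and states

Fix $u\in\mathcal D_\gamma$. A *program* over $u$ is a sequence $\pi=(Z_\xi)_{\xi<\ell}$ of *problems*. It is defined together with the categories $\mathcal S_\xi$ of *states of length $\xi$*, for $\xi\le\ell$.

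- A state of length $\xi$ is an extension $u\to(t,\chi)$ together with functions $v_\eta$ for $\eta<\xi$, each defined over $t$ in $M_\gamma$. Over the truncation of the state to length $\eta$, we require that $v_\eta\subseteq Z_\eta$, and that $\operatorname{dom}v_\eta$ consists of exactly those $z\in\operatorname{dom}Z_\eta$ whose level-$\gamma$ points lie in $\operatorname{dom}\chi$.
- A morphism of states is a morphism of $u/\mathcal D_\gamma$ under which every $v_\eta$ is extended.
- $Z_\xi$ is a global set for $\mathcal S_\xi$. It consists of pairs $(z,w)$ with $z$ a code of level $\gamma$ and $w\in W_\gamma\cup\{0,1\}$.

A *slot* is a pair $(\xi,z)$ with $z\in\operatorname{dom}Z_\xi$, and its code is $z$. We require the slots to be thin, with one bound valid in all the $\mathcal S_\xi$. A slot is *fired* in a state if its level-$\gamma$ points are constants of that state. Thus a generic adds a choice function for each $Z_\xi$, and a state records its values on the fired slots.

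We call $\mathcal S(u,\pi)=\mathcal S_\ell$ a *state site of level $\gamma$*. For a state $\sigma=(t,\chi,v)$ put $\sigma|\gamma=t$. If $\rho$ continues the program of $\mathcal S$, we write $\mathcal S[\rho]$ for the resulting state site. A program over $u$ is *closed* if its state site has an initial object lying over $u$.

The following facts are immediate by induction on length.

**(P1)** If $(t,\chi,v)$ is a state and $t\to t'$, then $(t',\chi,v)$ is a state extending it. More generally, suppose the lower parts of a chain of states have a cocone $t'$, and the union of the constants is thin. Then $t'$, with the unions of the $\chi$'s and of the $v$'s, is a state extending the chain. This uses that codes are finite.

**(P2)** A realization $r$ of $t$, compatible with that of $u$, realizes the state $(t,\chi,v)$ iff $\chi_\gamma\restriction N(r)=\chi^r$ and each $v_\eta^r$ is contained in the generic choice function. In that case, any morphism over $u$ representing $r$ in a realized state is a morphism of states. We therefore regard realizations of states as members of $W_\gamma$.

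**(P3)** For any state $\sigma$, the category $\sigma/\mathcal S$ is the state site of a closed program of the same length. To obtain it, restrict each problem to the extensions of $\sigma$, and allow only $\sigma$'s value at a slot fired in $\sigma$.

### Successor heights

An object $s$ of $\mathcal C_{\gamma+1}$ is a pair $(u,\pi)$, where $\pi$ is a closed program over $u\in\mathcal D_\gamma$ with no empty problems. Empty problems are always tacitly deleted. Write $\mathcal S(s)$ for its state site.

A morphism $d\to e$ is a functor $\mathcal S(e)\to\mathcal S(d)$ that can be written as
$$\mathcal S(e)\cong(\sigma/\mathcal S(d))[\rho]\longrightarrow\mathcal S(d).\tag{1}$$
Here the isomorphism commutes with the functors to $\mathcal D_\gamma$, the second functor is forgetful, and $\sigma$ is the image of the initial state. We call $\sigma$ the *state of $e$ in $\mathcal S(d)$*.

So an extension names more points and then adds more choice functions. Morphisms compose by (P3) and concatenation of programs. They restrict to $\mathcal D_\gamma$, and hence to $\mathcal C_\gamma$, through $\sigma$.

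For $s$ of height greater than $\gamma$, put
$$\mathcal S_\gamma(s)=\mathcal S(s|\gamma+1),\qquad E_\gamma(s)=\mathcal P(P_\gamma)\cap M_{\mathcal S_\gamma(s)}.$$
For $s$ of height $\lambda>0$, put
$$N(s)=\{y\in Y_\lambda: y\cap P_\gamma\in E_\gamma(s)\text{ for all sufficiently large }\gamma<\lambda\}.$$
If $\lambda$ is a successor, this is a condition on $\gamma=\lambda-1$ alone.

### Presentations and limit heights

A *presentation* of an extension $d\to e$ of height $\lambda$ consists of:

- a coding of the new atoms in $e|0$ by codes of level $-1$;
- for each $\gamma<\lambda$, a coding of the new level-$\gamma$ constants by codes in $H_\gamma$, defined over $e|\gamma$;
- for each $\gamma<\lambda$, a factorization (1).

Its *items* are the new atoms, the new constants, and the slots of the programs $\rho$. We require a single bound for all items together. This means that one function bounds the items of level at most $\gamma$ in $M_{\mathcal S_\gamma(e)}$, for every $\gamma<\lambda$.

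A presentation of an object $s$ is a presentation of $0\to s$. States and their extensions are presented in the same way; the items of a state include the slots of its program. Presentations compose.

For limit $\lambda$, the objects and morphisms of $\mathcal C_\lambda$ are the coherent sequences of objects and morphisms of lower height *that have a presentation*. It follows that at every height all objects and morphisms have presentations.

We can *pad* a presentation with nondecreasing bound $B$ by appending $B(|z|)$ zeros to each code $z$. Afterwards at most $|z|$ items have code $z$.

## 4. Four elementary lemmas

In this section $s$ is an object of $\mathcal C_\lambda$ or a state of level $\lambda$.

**Lemma 3 (lifting).** *Every extension $s|\beta\to t$ lifts, functorially, to an extension of $s$ with no new items of level $\ge\beta$. In particular, restrictions are projections.*

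*Proof.* Proceed upwards through the levels $\delta\ge\beta$. By (P1), the initial state of $\mathcal S_\delta(s)$ gives a state $\sigma$ over the new lower part. Take $\sigma/\mathcal S_\delta(s)$. If $s$ is a state, finish with (P1). The only new items are those of $s|\beta\to t$. ∎

**Lemma 4 (unions).** *Consider a well-ordered chain of presented extensions, with unions taken at earlier limits. If one function bounds the items at every stage, the chain has a union: a cocone whose items are exactly those occurring in the chain. Moreover, every $\omega$-chain has a union for suitable presentations.*

*Proof.* Take the union of the atoms, which is countable by thinness. Given the union below level $\gamma$, take the union of the functions $\chi$. Then concatenate the level-$\gamma$ programs added along the chain. As in (P3), restrict them to states over the new object of $\mathcal D_\gamma$ and prescribe the values that their slots receive along the chain.

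A slot fired in the union was fired at some stage, so this program is closed. Finitely many items with the same code already occur together at some stage, so the bound persists. For a chain of states, use (P1) at the top level.

For an arbitrary $\omega$-chain, pad the $n$th step so that all its codes have length at least $n$. Then $k(k+1)$ bounds the number of new items with a given code of length $k$. ∎

The next lemma makes power sets stabilise.

**Lemma 5 (orbits).** *Suppose the category of $s$ is a site, and let $\beta<\lambda$. The orbits of elements of $M_\beta$ over $s$ are the same as their orbits in $M_{\mathcal S_\beta(s)}$ over the initial state. Hence a set of elements of $M_\beta$ that is defined over $s$ is defined over $s|\beta+1$.*

*Proof.* Put $\mathcal S=\mathcal S_\beta(s)$. For $\sigma\in\mathcal S$, form $s[\sigma]$ by replacing $\mathcal S$ with $\sigma/\mathcal S$ and lifting by Lemma 3.

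Passing to a coslice does not change the model of a site. So $E_\delta(s[\sigma])=E_\delta(s)$ for $\delta\ge\beta$, and therefore
$$N(s[\sigma]|\delta)=N(s|\delta)\qquad(\delta>\beta).$$
It follows, level by level, that every extension $s\to e$ whose state in $\mathcal S$ is $\sigma$ factors through $s[\sigma]$.

Let $x,x'$ be in one orbit for $\mathcal S$. They are values of one name under two morphisms $\sigma_0\rightrightarrows\sigma$, where $\sigma$ is the state of some member $e$ of the generic. The composites $s[\sigma_0]\rightrightarrows s[\sigma]\to e$ show that $x,x'$ are in one orbit over $s$. The converse follows by projecting. ∎

Let $j$ be a fired slot of level $\gamma$ in a presented object. Define $j^\flat\in H_\gamma$ by replacing each level-$\gamma$ point in the code of $j$ with that constant's own code.

For a presented extension and a code $z$, let $F(z)$ be the number of slots $j$, of any level, that receive their value in the course of the extension and have $j^\flat$ a proper initial segment of $z$.

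**Lemma 6 (counting).** *Suppose the new items of an extension are divided into* seeds *and* generated items, *and that for every code $z$*
$$\#\{\text{generated items with code }z\}\le|z|\,F(z).\tag{2}$$
*If $B$ bounds the old items and the seeds together, then all the items have a bound depending only on $B$.*

*Proof.* Put $B'(0)=1$ and
$$B'(k)=B(k)+k\,4^kB'(k-1)^{k+1}.$$
We argue by induction on $k=|z|$. Let $j$ be counted by $F(z)$. The code of $j$ and the codes of its constants have length less than $k$. The slot $j$ is determined by three choices:

- a division of an initial segment of $z$ into unchanged letters and blocks standing for constants, in at most $4^k$ ways;
- the constants having those blocks as codes;
- a slot with the resulting code.

So $F(z)\le4^kB'(k-1)^{k+1}$, as required. ∎

The same count shows that the fired slots of a presented object, coded by $j\mapsto j^\flat$, form a thin family.

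## 5. Attaching a family of extensions

**Proposition 7.** *Let $\mathcal A$ be $\mathcal C_\lambda$ or a state site of level $\lambda$. Any two extensions of an object $s$ have an amalgam in which their only common constants are those of $s$.*

*Moreover, let $s$ be presented, and let $I\subseteq\mathrm{Ord}\times H_\lambda$ be thin and defined over $s$. For each orbit $o$ of $I$, let $s\to e_o$ be an extension and let $i_o\in o$ be defined over $e_o$. Then there are a presented extension $s\to s'$ and a function $i\mapsto r_i$ on $I$, defined over $s'|\lambda$, such that:*

**(a)** *for $i\in o$, $r_i$ is a realization of $e_o$ over $s$ taking $i_o$ to $i$;*

**(b)** *at most $|z|\,(I(z)+F(z))$ new items have code $z$, where $I(z)$ counts the members of $I$ whose code is a proper initial segment of $z$.*

The proof uses three lemmas, which rely only on earlier instances of the proposition.

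**Lemma 8 (completion).** *Let $\pi=(Z_\xi)_{\xi<\ell}$ be a program of level $\gamma$, and assume Proposition 7 for each $\mathcal S_\xi$ with $\xi<\ell$. Let $\sigma$ be a presented state of length $\eta$.*

*For $\eta\le\xi<\ell$, let $w_\xi$ be a partial function, defined over $\sigma|\gamma$, on codes whose level-$\gamma$ points are constants of $\sigma$. Suppose $w_\xi\subseteq Z_\xi$ holds over every state of length $\xi$ that extends $\sigma$ and the earlier $w$'s.*

*Then some state of length $\ell$ extends $\sigma$ and all the $w_\xi$. Counting the slots of $\pi$ as old, its new items satisfy (2).*

*Proof.* We build a chain of presented states of increasing length, maintaining (2). Lemma 6 gives one bound throughout, so Lemma 4 and (P1) supply unions.

Suppose we have reached a state $\tau$ of length $\xi$. Begin with $v=w_\xi$. Let $D$ be the set of slots of $Z_\xi$ that are fired in $\tau$ but have no value under $v$.

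Code $j\in D$ by $j^\flat$, with a tag recording the positions and tags of the substituted constants. This identifies $D$ with a thin subset of $\mathrm{Ord}\times H_\gamma$. The decoding map is defined over $\tau|\gamma$.

For each orbit $o$ of $D$, choose an extension $e_o$ of $\tau$, a slot $j_o\in o$, and a value $a_o$ that $Z_\xi$ allows at $j_o$. We may take both to be defined over $e_o|\gamma$. Proposition 7 for $\mathcal S_\xi$ gives an extension $\tau'$ and realizations $r_j$. Put
$$v(j)=a_o^{\,r_j}\qquad(j\in o).$$
The enlarged $v$ is contained in $Z_\xi$ and is defined over $\tau'|\gamma$.

Further slots may be fired in $\tau'$. Repeat the step $\omega$ times and take the union. Every fired slot of $Z_\xi$ now has a value, so we have a state of length $\xi+1$.

Each slot receives its value only once. Adding the inequalities (b) therefore gives (2). ∎

In particular, $\mathcal S[\rho]\to\mathcal S$ is a projection: extend the reduct of a state, and complete its old values. Taking coslices shows that the functor $s/\mathcal C_{\gamma+1}\to\mathcal S(s)$, sending an extension to its state, is also a projection. This justifies the definitions of $E_\gamma$ and $N$, and shows that they increase along extensions.

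The next lemma is a form of mutual genericity.

**Lemma 9 (products).** *Let $\mathcal S_1=\mathcal S[\rho_1]$ and $\mathcal S_2=\mathcal S[\rho_2]$ have level $\gamma$. Each program pulls back to the other site, and*
$$\mathcal S_1[\rho_2]=\mathcal S_1\times_{\mathcal S}\mathcal S_2=\mathcal S_2[\rho_1].$$
*In the model of this site, every subset of $P_\gamma$ in $M_{\mathcal S_1}\cap M_{\mathcal S_2}$ belongs to $M_{\mathcal S}$.*

*Proof.* Suppose the reducts of $\tau_1\in\mathcal S_1$ and $\tau_2\in\mathcal S_2$ both extend $\sigma'\in\mathcal S$. Amalgamate the reducts over $\sigma'$. Using the two projections, extend $\tau_1$ and $\tau_2$ alternately, each time covering the latest reduct. After $\omega$ steps take unions. This gives a *joint extension* of $\tau_1$ and $\tau_2$ over $\sigma'$ in the fibre product.

Hence both functors out of the fibre product are projections. Apply this to initial segments of the programs. By induction, each problem pulls back and the displayed equalities hold.

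Now let $R\subseteq P_\gamma$ have a name over $\tau_1$ and a name over $\tau_2$, equal over the pair $(\tau_1,\tau_2)$. Let $\sigma$ be the common reduct. Take an extension $\sigma\to\sigma'$ and a point $p$ defined over $\sigma'$.

For $k=1,2$ there are extensions of $\tau_k$ whose reduct extends $\sigma'$, and each decides whether $p\in R$. Any such extension of $\tau_1$ and any such extension of $\tau_2$ have a joint extension over $\sigma'$, so they give the same answer. The answer therefore depends only on $\sigma\to\sigma'$ and $p$. The pairs with positive answer form an $\mathcal S$-name for $R$. ∎

**Lemma 10.** *$\mathcal C_{\gamma+1}$ is small.*

*Proof.* Given a state $(t,\chi,v)$, associate to each code $z$ the finite list of values $v_\xi(z)$, in order of $\xi$. This function is defined over $t$. It determines $v$ by induction on $\xi$, because the truncated state determines $\operatorname{dom}v_\xi$.

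So there is an infinite cardinal $\kappa$, independent of the program, bounding the number of states. Take $\kappa$ also to bound the number of orbits, over any $t\in\mathcal C_\gamma$, of finite strings from $\omega\cup U_\gamma\cup Y_\gamma$.

Each such orbit lies in only finitely many of the sets $\operatorname{dom}v_\xi$. So a state fires slots from at most $\kappa$ problems. By Lemma 8, every nonempty problem has a slot fired in some state of full length. Hence a program without empty problems has length less than $\kappa^+$, and these programs form a set. ∎

### Proof of Proposition 7

Amalgamation is the case where $I$ consists of two codes of level $-1$. In that case the construction below produces actual morphisms and uses only the models of earlier sites. We run it first for that case. Then $\mathcal A$ is a site and Lemma 5 applies, so we can run it for general $I$.

If $\mathcal A$ is a state site, replace it by $s/\mathcal A$. Enlarge each $e_o$ so that, when $o$ has level $\beta\ge0$, the element $i_o$ is defined over $e_o|\beta$ and its level-$\beta$ points are constants of $e_o$. Fix padded presentations of the extensions $s\to e_o$.

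Write $\hat\imath$ for the code of $i$. Tags and code lengths are constant on an orbit. So within one orbit, the concatenation $\hat\imath^\frown z$ determines both $i$ and $z$.

We construct presented extensions $s^\gamma$ of $s|\gamma$ for $\gamma\le\lambda$, with $s^\delta|\gamma$ extending $s^\gamma$ whenever $\gamma<\delta$. For each $i\in o$ of level $<\gamma$, we construct a realization $r_i^\gamma$ of $e_o|\gamma$ over $s|\gamma$ taking $i_o$ to $i$. These are coherent in $\gamma$, and $i\mapsto r_i^\gamma$ is defined over $s^\gamma$. We maintain
$$N(r_i^\gamma)\subseteq N(s^\gamma),\qquad N(r_i^\gamma)\cap N(r_{i'}^\gamma)\subseteq N(s|\gamma)\quad(i\ne i').\tag{3}$$

**Bookkeeping.** The seeds are the items copied from the $e_o$, together with at most one slot $\hat\imath^\frown0$ for each $i$. The $i$th copy of an item with code $z$ gets code $\hat\imath^\frown z$. By padding, at most $|y|\,I(y)$ seeds have code $y$.

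All other new items come from Lemma 8 and satisfy (2). This proves (b). By Lemma 6, it also gives one bound valid throughout the construction.

**Height $0$.** Only countably many $i$ have level $-1$. For each of them, add to $s|0$ a disjoint copy of the new atoms of $e_o$.

**From $\gamma$ to $\gamma+1$.** Let $\mathcal S=\mathcal S_\gamma(s)$, with initial state $(s|\gamma,\chi,v)$. The presentations give
$$\mathcal S_\gamma(e_o)\cong(\sigma_o/\mathcal S)[\rho_o],\qquad\sigma_o=(e_o|\gamma,\chi_o,v^o).$$
Write $r_i$ for $r_i^\gamma$.

*Step 1: copy the constants.* Put $\chi'=\chi\cup\bigcup_i\chi_o^{r_i}$, the union being over all $i$ of level $<\gamma$. By (3), distinct copies have only $\operatorname{dom}\chi$ in common, and
$$\chi'\restriction N(s|\gamma)=\chi,\qquad\chi'\restriction N(r_i)=\chi_o^{r_i}.$$
Thus $(s^\gamma,\chi')$ extends $(s|\gamma,\chi)$ in $\mathcal D_\gamma$, and each $r_i$ realizes $(e_o|\gamma,\chi_o)$.

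*Step 2: complete the old choice functions.* Put $w_\xi=v_\xi\cup\bigcup_i(v_\xi^o)^{r_i}$. If a slot occurs in two copies, its level-$\gamma$ points lie in $\operatorname{dom}\chi$, and both copies agree there with $v_\xi$. So $w_\xi$ is a function.

Consider a state of length $\xi$ extending $(s^\gamma,\chi')$ and the earlier $w$'s. Over it, each $r_i$ realizes the truncation of $\sigma_o$, by (P2). Hence $w_\xi\subseteq Z_\xi$.

Lemma 8 now gives a state $\sigma\in\mathcal S$ over which each $r_i$ realizes $\sigma_o$.

*Step 3: treat the indices of level $\gamma$.* For each orbit $o$ of level $\gamma$, add to $\sigma/\mathcal S$ the problem
$$\{(\hat\imath^\frown0,w): i\in o,\ w\text{ realizes }\sigma_o\text{ and takes }i_o\text{ to }i\}.$$
By Lemma 5, $o$ is an orbit in $M_{\mathcal S}$, so every $i\in o$ has such a $w$. Call the resulting state site $\mathcal S^*$, and let $r_i$ be the generic value at this slot.

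Now $r_i$ is globally defined for every $i$ in the set $K$ of indices of level at most $\gamma$. Say that a state *captures* $i$ if $r_i$ is represented by a morphism from $\sigma_o$ to its reduct in $\mathcal S$. Every $i$ is captured by some member of any generic.

Over a capturing state, $i$ is defined and its level-$\gamma$ points are constants. So $\hat\imath^\frown z$ has all its level-$\gamma$ points constant iff $z$ does.

*Step 4: copy the programs.* Well-order the orbits. Continue $\mathcal S^*$ by a program $\Pi^K$ with one problem for each pair $(o,\xi)$, ordered lexicographically. This problem consists of the pairs $(\hat\imath^\frown z,w)$ such that $i\in o\cap K$ and $(z,w)$ belongs to the $\xi$th problem of $\rho_o$, evaluated in the *$i$th copy*. The $i$th copy is given by $r_i$ and the earlier choice functions $z\mapsto v_{o,\eta}(\hat\imath^\frown z)$.

To justify this definition, we prove the following by induction on $(o,\xi)$, simultaneously for all coslices of $\mathcal S^*$ and all their global subsets of $K$:

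> Above a state capturing $i$, the site built so far is the fibre product of the $i$th copy and the site built for $K\setminus\{i\}$. The product is taken over the corresponding coslice of $\mathcal S$.

Given this, Lemma 9 shows that the functor to the $i$th copy is a projection. A generic therefore induces a generic for every copy, and the next problem is well defined and global.

That problem is the disjoint union of its $i$th part and the problem for $K\setminus\{i\}$. An assignment of values splits accordingly. So the fibre product description persists. It passes to limit lengths directly from the definition of a state.

*Step 5: close the program.* By Lemma 8, extend $\sigma$ to a state $\tau$ of $\mathcal S^*[\Pi^K]$. Let $s^{\gamma+1}$ be the object with state site $\tau/\mathcal S^*[\Pi^K]$.

Let $s''$ be an extension of $s^{\gamma+1}$ whose state captures $i$. By Step 4 and Lemma 9, $\mathcal S_\gamma(s'')$ is obtained by adding a program to a coslice of $\mathcal S_\gamma(e_o)$. This gives a morphism $e_o|\gamma+1\to s''$ over $s|\gamma+1$, natural in $s''$. Its level-$\gamma$ slots are the slots of $s|\gamma+1\to s''$ outside the $i$th copy.

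These morphisms define $r_i^{\gamma+1}$. By naturality they form a name over $s^{\gamma+1}$ for the function $i\mapsto r_i^{\gamma+1}$.

For $i'\ne i$, the $i'$th copy belongs to the other factor in Step 4. So Lemma 9 gives
$$E_\gamma(r_i^{\gamma+1})\subseteq E_\gamma(s^{\gamma+1}),\qquad E_\gamma(r_i^{\gamma+1})\cap E_\gamma(r_{i'}^{\gamma+1})\subseteq E_\gamma(s).\tag{4}$$
This proves (3) at height $\gamma+1$.

**Limit $\gamma$.** For each $\delta<\gamma$, take the union of the chain $(s^\beta|\delta)_{\delta\le\beta<\gamma}$. By the uniform bound and Lemma 4, these unions form a presented extension $s^\gamma$ of $s|\gamma$.

Let $i$ have level $\beta<\gamma$. Let $s''$ be any extension of $s^\gamma$ in which $r_i^{\beta+1}$ is represented by a morphism over $s|\beta+1$. Such extensions occur in every generic.

Whenever $r_i^\delta$ is represented in $s''|\delta$, (P2) shows that $i$ is captured at level $\delta$. Step 5 then extends the morphism canonically to height $\delta+1$.

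At a limit height these morphisms have a presentation. Up to height $\beta+1$, use any presentation. Above it, use the items of $s|\gamma\to s''$ outside the $i$th copy, which form a subfamily of a thin family.

We therefore obtain morphisms $e_o|\gamma\to s''$, natural in $s''$, and these define $r_i^\gamma$. Condition (3) follows from (4) at all sufficiently large levels below $\gamma$.

**Conclusion.** For $\mathcal A=\mathcal C_\lambda$, take $s'=s^\lambda$. For a state site, perform Steps 1 and 2 once more at level $\lambda$. This uses Proposition 7 only for shorter programs. In the amalgamation case, Step 1 gives the assertion about common constants. ∎

This completes the induction defining the tower.

## 6. A model with atoms

**Lemma 11.** *Every $t\in\mathcal C_\gamma$ has an extension $t'$ with an element $y\in N(t')\setminus N(t)$ defined over $t'$. Consequently $\chi_\gamma:P_\gamma\to X_\gamma$ is onto, and every state of level $\gamma$ has an extension with a new constant.*

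*Proof.* The consequences follow from the first assertion. Given $(t,\chi)$ and $x\in X_\gamma$ defined over $t$, pass to $(t',\chi\cup\{(y,x)\})$. For states, then apply Lemma 8.

We prove the first assertion by induction. For $\gamma=0$, add an atom. For $\gamma>0$, add at each level $\beta<\gamma$ the problem
$$\{(\langle p\rangle,b):p\in P_\beta,\ b\in\{0,1\}\},$$
prescribing the value $0$ at the constants. These slots have distinct codes, so we obtain an extension $t'$. Let $y$ be the set of points with generic value $1$. Then $y\in N(t')$.

Suppose $y\cap P_\beta\in E_\beta(t)$. Then over some state $(\sigma,v)$ of $\mathcal S_\beta(t')$, this set equals a set $R$ defined over $\sigma\in\mathcal S_\beta(t)$. By induction, extend $\sigma$ to a state $\sigma'$ with a new constant $p$ defined over it. The state $\sigma'$ decides whether $p\in R$. But $v$ can be extended by $0$ at all new constants, or by $1$. This is a contradiction, so $y\notin N(t)$. ∎

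Let $\mathcal C$ be the class category of objects of bounded height, continued upwards with no further items. It has amalgamation by Proposition 7. Lemmas 3 and 5 hold for it with the same proofs.

Fix a generic for $\mathcal C$, which exists because $V$ is countable. It restricts to a generic for every $\mathcal C_\lambda$. Let $M$ consist of the members of $\bigcup_\lambda M_\lambda$ built from atoms in $A$ only. Homogeneity, and definability in $V$ of truth for each formula, hold for $M$ by the same back-and-forth and recursion as in §2.

**Proposition 12.** *$M$ satisfies ZFA + PAx.*

*Proof.* Only Separation, Power Set and Collection need checking for ZFA. Let $x\in M\cap M_\beta$, and let $x$ and all parameters be defined over $s\in\mathcal C$.

By homogeneity and Lemma 5, a subset of $x$ definable in $M$ is a union of orbits of $M_{\mathcal S_\beta(s)}$. The set of these orbits belongs to $V$, by definability of truth. So the subset belongs to $M_{\beta+1}$. This proves Separation. It also shows that $\mathcal P(x)^M=\mathcal P(x)^{M_{\beta+1}}$, which proves Power Set.

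For Collection, choose in $V$, for each orbit of $x$, an extension of $s$ with names for a member of that orbit and for a witness. These form a set, so their heights and ranks are bounded. Their realizations give witnesses for all members of $x$ within a single set of $M$.

Next, each $P_\gamma$ is projective. A family $(Z_p)_{p\in P_\gamma}$ of nonempty sets is defined over some $s\in\mathcal C_\lambda$ with $\lambda>\gamma$. Code $p$ by $\langle p\rangle$, which is a thin coding. For each orbit $o$, choose $s\to e_o$ with $p_o\in o$ and $z_o\in Z_{p_o}$ defined over $e_o$. Proposition 7 gives an extension of $s$ over which
$$p\longmapsto z_o^{\,r_p}\qquad(p\in o)$$
is a choice function. Every extension of $s$ is realized, so $M$ contains such a function.

Finally, any set $x\in M$ is contained in $X_\gamma$ for large $\gamma$. Subsets of projective sets are projective. By Lemma 11, $\chi_\gamma^{-1}[x]$ is a projective set mapping onto $x$. ∎

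In particular, $M$ satisfies DC.

**Lemma 13.** *The following hold in $M$.*

1. *There is no sequence $(C_\beta)_{\beta<\omega_1}$ of nonempty countable sets $C_\beta\subseteq P_\beta$.*
2. *$P_0$ is not a well-ordered union of countable sets.*

*Proof.* We first show that a countable set $C\subseteq P_\beta$ defined over $s$ consists of constants of $s$. Pass to an extension over which an enumeration of $C$ is defined. By an $\omega$-chain and Lemma 4, extend further to an object $e$ in which every member of $C$ is a constant. Amalgamate two copies of $e$ over $s$ as in Proposition 7. The members of $C$ are constants of both copies, hence of $s$.

For (2), suppose such a family were defined over $s$. Then every point of $P_0$ would be a constant of $s$, contrary to Lemma 11.

For (1), suppose such a sequence is defined over $s$, and fix a presentation of $s$. Let $C$ be the set of points of level $<\omega_1$ whose orbit over $s$ is countable. It contains every $C_\beta$, and it consists of constants of $s$.

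The coding is defined over $s$. So the points occurring in the code of a member of $C$ also belong to $C$, and they have lower level. Put $D_0=\varnothing$, and let $D_{n+1}$ consist of the members of $C$ whose codes use only points of $D_n$.

By thinness and DC, each $D_n$ is countable. By induction on levels, $C=\bigcup_nD_n$. So $C$ is countable, although it meets every level below $\omega_1$. This is a contradiction. ∎

## 7. Removing the atoms

Only the set $A$ of atoms remains to be removed, because all higher points are sets of lower points. Force over $M$ with the finite partial functions $A\times\omega\to2$, and let $c$ be generic. Forcing does not require choice, and $M[c]$ satisfies ZFA.

We use the following fact in $M$.

$(*)$ *Let $R$ be a definable class of pairs $(q',x)$ with $q'\le q$, whose first coordinates are dense below $q$. Then $R$ contains a sequence $(q_n,x_n)_{n<\omega}$ such that $\{q_n:n<\omega\}$ is predense below $q$.*

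To prove it, use Collection and DC to close off in $\omega$ steps. This gives a countable $D\subseteq A\times\omega$ containing $\operatorname{dom}q$, and countably many pairs in $R$, such that every extension of $q$ with domain in $D$ is extended by a chosen condition with domain in $D$. Any $q'\le q$ is then compatible with a chosen extension of $q'\restriction D$.

**PAx is preserved.** Let $P$ be projective in $M$, and let $q\in c$ force that each $\dot Z_p$, for $p\in P$, is nonempty. By $(*)$, each $p$ has a sequence $(q_n,\dot z_n)$ such that the $q_n$ are predense below $q$ and $q_n\Vdash\dot z_n\in\dot Z_p$.

By Collection and projectivity, choose such a sequence for every $p$ at once in $M$. In $M[c]$, evaluate $\dot z_n$ at the least $n$ with $q_n\in c$. This is a choice function, so $P$ remains projective.

Every set of $M[c]$ is a surjective image of a subset of a set of names in $M$. It is therefore an image of a subset of a projective set. So PAx holds in $M[c]$.

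**Choice still fails.** Suppose $q$ forces that $\dot f$ maps an ordinal into a set of $M$. By $(*)$, the possible values of each $\dot f(\alpha)$ below $q$ form a countable set, and the sequence of these sets belongs to $M$.

Hence $\omega_1$ is preserved. By Lemma 13, in $M[c]$ the family $(P_\beta)_{\beta<\omega_1}$ has no choice function, and $A$ cannot be well-ordered.

**Passing to pure sets.** The generic assigns distinct reals $c_a$ to the atoms. Define by recursion
$$\iota(a)=(0,c_a)\quad(a\in A),\qquad\iota(x)=(1,\{\iota(y):y\in x\})\quad(x\text{ a set}).$$
This injects $M[c]$ into its class of pure sets, which is a model of ZF. So every set of $M[c]$ is in bijection with a pure set.

Functions between pure sets are pure. Therefore PAx and the failure of choice for an $\omega_1$-indexed family both pass to this model of ZF. In it, the set of reals $\{c_a:a\in A\}$ cannot be well-ordered. This proves Theorem 1. ∎
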